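# Every expander has a spanning expander with girth proportional to its diameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** Benjamini, Fraczyk and Kun conjectured that every bounded-degree expander has a spanning subgraph that is an expander and has girth proportional to its diameter. They proved this when the spectral gap is close to the degree. We prove the conjecture in full, with polynomial bounds. We also show that the diameter-to-girth ratio can be made smaller than any constant $K>2$, however weak the original expansion is. The same proof gives a nonamenable spanning tree in every connected nonamenable graph of bounded degree.

## 1. Introduction

Graphs are finite or countable, have at least two vertices, and are simple unless stated otherwise. For a graph $G$ with $n\le\infty$ vertices, let $\partial_G S$ be the edge boundary of $S$, and put
$$h(G)=\inf\{|\partial_GS|/|S| : S\text{ finite},\ 0<|S|\le n/2\}.$$
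Forests have infinite girth. Logarithms are natural.

**Conjecture** ([BF], [BFK, Conjecture 1.1]). *For all $\varepsilon>0$ and $D$ there are $\kappa,K>0$ such that every finite graph $G$ with maximum degree at most $D$ and $h(G)>\varepsilon$ has a spanning subgraph $H$ with $h(H)>\kappa$ and $\operatorname{diam}(H)<K\operatorname{girth}(H)$.*

### Previous results

Suppose that $G$ has maximum degree at most $D$ and that, for each $j\le g$, every vertex lies on at most $(D/8\delta)^j$ cycles of length $j$. The main theorem of Benjamini, Fraczyk and Kun [BFK] gives a spanning subgraph $H$ of girth at least $g$ with
$$|\partial_HS|\ge \frac{\delta}{2D}|\partial_GS|-(2\log D+4)|S|\quad\text{for all }S. \tag{1}$$
Their first version assumes regularity, and the revised version does not.

They deduce the conjecture when the second Laplacian eigenvalue is at least $(1-c/\log D)D$, for a small absolute constant $c>0$. To my knowledge this is the best previous result. By the Alon–Boppana bound it applies only to graphs of large degree; for example, it covers no family of cubic expanders.

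Kun [K] found large-girth spanning *Lipschitz* subgraphs of expanders. Their edges join vertices at bounded distance and need not be edges of $G$. For infinite graphs, Benjamini and Schramm [BS] proved that $h(G)>0$ gives a subtree, not necessarily spanning, with positive Cheeger constant. They obtained a spanning forest with positive Cheeger constant when the vertex expansion is at least $1$.

### New results

**Theorem 1.** *For every $\eta\in(0,1]$ there is $C=C(\eta)$ with the following property. Let $0<\phi\le1$ and $A\ge1$. Let $G$ be a finite $n$-vertex graph with maximum degree at most $D$ and $h(G)\ge\phi D$. Then $G$ has a spanning subgraph $H$, of maximum degree at most $6000\phi^{-2}$, such that*
$$h(H)\ge\Big(\frac{\phi}{2A}\Big)^{C},\qquad \operatorname{girth}(H)\ge A\log n,\qquad \operatorname{diam}(H)\le(2+\eta)\operatorname{girth}(H)+\Big(\frac{2A}{\phi}\Big)^{C}.$$

**Corollary 2.** *The conjecture is true. One may take either*

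*(a) $1/\kappa$ and $K$ polynomial in $D/\varepsilon$, or*

*(b) any $K>2$, with $\kappa$ depending only on $K$ and $\varepsilon/D$.*

*Proof.* Put $\phi=\varepsilon/D$ and $A=1$. For (a), take $\eta=1$. For (b), take $\eta=\min\{1,(K-2)/2\}$. Theorem 1 suffices if $\eta\log n>(2/\phi)^C$. Otherwise $n$ is bounded, and we take a spanning tree, which has $h\ge 2/n$. ∎

A large bounded-degree expander contains a cycle, so its girth is at most $2\operatorname{diam}+1$. Hence the constant $2$ in (b) cannot be replaced by anything below $1/2$.

**Theorem 3.** *There is an absolute constant $C$ such that every infinite connected graph with maximum degree at most $D$ and $h(G)\ge\phi D>0$ has a spanning tree with Cheeger constant at least $(\phi/2)^C$.*

We also strengthen (1) itself. The error term no longer depends on $D$, and the degrees of $H$ are controlled.

**Theorem 4.** *Let $G$ have maximum degree at most $D$, and let $1\le\delta\le D$. Suppose that for $3\le j<g$ every vertex lies on at most $(D/8\delta)^j$ cycles of length $j$. Then $G$ has a spanning subgraph $H$ with girth at least $g$ and maximum degree at most $22\delta$ such that*
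$$|\partial_HS|\ge \frac{\delta}{2D}|\partial_GS|-(\log\delta+4)|S|\quad\text{for all finite }S.$$

### Method and credit

A high power of $G$ is an excellent expander. The obstacle, pointed out in [BF, BFK], is to return from a subgraph of that power to a subgraph of $G$.

We use the power only on a very sparse set of *terminals*, which we join by random walks conditioned to end at terminals. The Local Lemma makes the resulting graph on the terminals an expander of large girth. At the same time it ensures that two walks meet only near a common end. These meetings are removed by passing to a tree around each terminal. The unused vertices are then attached as small pendant trees.

Excluding short cycles by the Local Lemma follows [K, BFK]. Applying it to connected sets to obtain expansion follows [FM, BL, BFK]. Random walks were used to route paths in expanders by Broder, Frieze and Upfal [BFU]; see [BJ] for a recent use. Sparsification with degree-independent error, but without a girth conclusion, appears in [BST].

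## 2. Tools

We use the general and symmetric forms of the Lovász Local Lemma [EL; AS, Chapter 5]. In all applications the underlying independent variables take finitely many values, and each bad event depends on finitely many of them. By compactness, a countable family of such events can be avoided if every finite subfamily can.

Let $(\xi_v)_{v\in I}$ be such variables. Suppose that each bad event $\mathcal B$ has a nonempty finite *support* $S(\mathcal B)\subseteq I$ whose variables determine it. The *load* at $v$ is
$$\sum_{\mathcal B:\ v\in S(\mathcal B)}2^{|S(\mathcal B)|}\Pr(\mathcal B).$$

**Lemma 5.** *If every load is at most $1/2$, then some outcome avoids all bad events.*

*Proof.* We may assume the family is finite. Put $x(\mathcal B)=2^{|S(\mathcal B)|}\Pr(\mathcal B)\le 1/2$. For each $v$, the product of $1-x(\mathcal B')$ over the events with $v\in S(\mathcal B')$ is at least $1/2$. So the product over the events whose support meets $S(\mathcal B)$ is at least $2^{-|S(\mathcal B)|}$. This verifies the hypothesis of the general Local Lemma. ∎

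**Lemma 6.** *Let $w$ be a symmetric nonnegative matrix on $I$ with row sums at most $\rho$. The weight of a tree with vertices in $I$ is the product of $w$ over its edges. Fix $u\in I$.*

*(a) The $s$-vertex trees containing $u$ have total weight at most $(4\rho)^{s-1}$.*

*(b) If $r\ge11\rho$, then $2^{r+1}$ times the total weight of the $r$-edge stars containing $u$ is at most $2(r+1)2^{-r}$.*

*Proof.* (a) There are at most $4^{s-1}$ rooted plane trees with $s$ vertices. For each of them, the maps to $I$ sending the root to $u$ have total weight at most $\rho^{s-1}$.

(b) The vertex $u$ is the centre or a leaf. So the total weight is at most $\rho^r/r!+\rho^r/(r-1)!\le(r+1)(e\rho/r)^r$, and $e/11<1/4$. ∎

If $X$ is a finite sum of independent indicators, then for every real $a$,
$$\Pr(X\le a)\le e^a\,\mathbb E e^{-X}\le\exp(a-0.6\,\mathbb EX). \tag{2}$$

We also use two standard inequalities.

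* **McDiarmid's inequality** [McD]. Let $X$ be a function of finitely many independent variables, and suppose that changing the $i$th variable changes $X$ by at most $c_i$. Then for $a>0$, each of $\Pr(X\ge\mathbb EX+a)$ and $\Pr(X\le \mathbb EX-a)$ is at most $\exp(-2a^2/\sum c_i^2)$.
* **Cheeger's inequality** [D, M]. Let $\mathcal L$ be the combinatorial Laplacian of a graph $G$ with maximum degree at most $D$. Then $\langle\mathcal Lf,f\rangle\ge\frac{h(G)^2}{2D}\|f\|_2^2$. This holds for all $f\perp\mathbf 1$ if $G$ is finite, and for all square-summable $f$ if $G$ is infinite.

## 3. Proof of Theorem 4

Put $q=\delta/D$. As in [BFK], each vertex selects each incident edge independently with probability $q$. The graph $H$ consists of the edges selected by at least one end. The variable $\xi_v$ is the selection made by $v$. Edges belong to $H$ independently, each with probability at most $2q$, so we may use Lemma 6 with $\rho=2\delta$.

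There are three kinds of bad events. Each is supported on the vertices involved.

*Short cycles.* A given cycle of length $j<g$ lies in $H$. The load is at most $\sum_{j\ge3}2^j(2q)^j(8q)^{-j}=1/4$.

*Large degrees.* A given star with $r=\lceil22\delta\rceil$ edges lies in $H$. The load is at most $2(r+1)2^{-r}<1/100$.

*Small boundaries.* For a nonempty finite set $S$, let $X_S$ count the edges of $\partial_GS$ selected by their end in $S$. The bad event is that $H[S]$ is connected and
$$X_S<\tfrac q2|\partial_GS|-(\log\delta+4)|S|.$$
These two conditions are independent. By (2), the second has probability at most $(e^4\delta)^{-|S|}$. We bound the first by a sum over spanning trees of $S$. By Lemma 6(a), the load is at most
$$\sum_{s\ge1}2^s(8\delta)^{s-1}(e^4\delta)^{-s}\le\frac18\sum_{s\ge1}(16e^{-4})^s<\frac1{10}.$$

By Lemma 5, some $H$ avoids all these events. It has the required girth and maximum degree. Given a finite set $S$, let $S_1,S_2,\dots$ be the vertex sets of the components of $H[S]$. Then
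$$|\partial_HS|=\sum_i|\partial_HS_i|\ge\sum_iX_{S_i}\qquad\text{and}\qquad\sum_i|\partial_GS_i|\ge|\partial_GS|.$$
The required inequality follows. ∎

**Corollary 7.** *If $G$ has maximum degree at most $D$ and $h(G)\ge\phi D$, where $0<\phi\le 1$, then $G$ has a spanning subgraph $G'$ with maximum degree at most $6000\phi^{-2}$ and $h(G')\ge\phi$.*

*Proof.* Put $\delta=256\phi^{-2}$. If $D<\delta$, take $G'=G$. Otherwise apply Theorem 4 with $g=3$. This gives $h(G')\ge128/\phi-2\log(16/\phi)-4\ge1$. ∎

## 4. The main proposition

Fix an integer $k\ge1$. For a large integer $\ell$, put
$$R=\ell^2,\qquad L=\ell^3,\qquad d=L^k,\qquad \Delta=dL.$$
Thus $L^2\le\Delta\le d^2$. From now on, $O(\cdot)$ and $o(\cdot)$ refer to $\ell\to\infty$ with $k$ fixed. They are uniform in the graph and in its vertices.

**Proposition 8.** *Let $\ell\ge\ell_0(k)$ and $2\le D\le\ell$. Let $G$ have $n$ vertices, where $\Delta^{131}\le n\le\infty$. Suppose that $G$ has maximum degree at most $D$ and $h(G)\ge2D\ell^{-1/4}$. Then $G$ has a spanning subgraph $H$ with $h(H)\ge\Delta^{-245}$ and the following properties. If $n=\infty$, then $H$ is a forest. If $n<\infty$, then*
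$$\operatorname{girth}(H)\ge(R-2\ell)\frac{\log n-31\log\Delta}{\log(32\Delta)},\qquad \operatorname{diam}(H)\le\frac{2R\log n}{\log(d/32)}+\Delta^{245}. \tag{3}$$

*Proof of Theorems 1 and 3 from Proposition 8.* Let $G'$ be given by Corollary 7. Put $D_0=6000\phi^{-2}$ and $k=\lceil4/\eta\rceil$. Let $\ell$ be the least integer that is at least $A$, at least $(2D_0/\phi)^4$, and at least a sufficiently large constant depending on $\eta$. Then $\Delta^{246}\le(2A/\phi)^C$ for a suitable $C=C(\eta)$.

If $n<\Delta^{131}$, a spanning tree of $G'$ satisfies Theorem 1. Otherwise apply Proposition 8 to $G'$ with degree bound $D_0$. For finite $n$ we get
$$\operatorname{girth}(H)\ge\frac{R-2\ell}{2\log(32\Delta)}\log n\ge\ell\log n\ge A\log n .$$
Moreover,
$$\frac{2R}{R-2\ell}\cdot\frac{\log(32\Delta)}{\log(d/32)}=2+\frac2k+o(1)\le2+\eta.$$
So (3) gives
$$\operatorname{diam}(H)\le(2+\eta)\operatorname{girth}(H)+62R\log\Delta+\Delta^{245}.$$
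This proves Theorem 1.

For Theorem 3, take $A=\eta=1$ and extend the forest $H$ to a spanning tree of $G$. Adding edges cannot decrease the Cheeger constant. ∎

Sections 5–7 prove Proposition 8.

## 5. Choosing the terminals

Write $V=V(G)$ and put
$$\tau=\Delta^{-5},\qquad p=\Delta^{-30},\qquad m=\Delta^{120},\qquad\zeta=\Delta^{-130}.$$

### The random walk

Let $P=I-\mathcal L/(2D)$. This matrix is symmetric, stochastic and positive semidefinite. Let $(X_i)$ be the Markov chain with transition matrix $P$. Let $\Pi$ be the matrix with all entries $1/n$, so that $\Pi=0$ if $n=\infty$.

By Cheeger's inequality, $\|P^t-\Pi\|\le(1-\ell^{-1/2})^t$ in operator norm. Since $e^{-\sqrt\ell}+1/n\le\zeta$ for large $\ell$, we have
$$\|P^t-\Pi\|\le\zeta\quad\text{and}\quad P^t(x,y)\le\zeta\qquad(t\ge\ell,\ x,y\in V). \tag{4}$$

Put $\Gamma=\sum_{i=0}^{2\ell-1}P^i$. This matrix is symmetric, has row sums $2\ell$, and satisfies $\Gamma(x,x)\ge1$.

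### Tame walks and exact walks

Walks are allowed to stay in place. The *trace* of a walk $w=(w_0,\dots,w_t)$ is the graph formed by its vertices and the edges it traverses. Its *span* is the distance from $w_0$ to $w_t$ in the trace. Call $w$ *exact* if its span is $R$. Call it *tame* if $w_i\ne w_j$ whenever $|i-j|\ge\ell$.

**Lemma 9.** *A tame walk of length $L$ has span at least $R$. It has an exact initial segment of some length $t\in[R,L]$.*

*Proof.* Let $f(x)$ be the time of the first visit to $x$. Tameness gives $i-\ell<f(w_i)\le i$. Hence $f$ changes by at most $\ell$ along each edge of the trace. As $f(w_0)=0$ and $f(w_L)>\ell(R-1)$, the span is at least $R$.

The span of an initial segment starts at $0$ and increases by at most $1$ with each step. This gives the second claim. ∎

By (4),
$$\Pr\nolimits_x\big((X_0,\dots,X_L)\text{ is not tame}\big)\le L^2\zeta. \tag{5}$$
Define a measure $\nu_x$ on $V$ by
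$$\nu_x(y)=\sum_{t=R}^L\Pr\nolimits_x\big((X_0,\dots,X_t)\text{ is exact and }X_t=y\big).$$
Lemma 9 and (5) give $\nu_x(V)\ge1/2$. By (4), $\nu_x(y)\le L\zeta$ for all $y$.

### Clusters

Every component of $G$ has at least $m$ vertices, since $h(G)>0$ and $n\ge m$. Take a maximal family of disjoint connected $m$-vertex sets. Each component of the remaining graph has fewer than $m$ vertices and is adjacent to a member of the family. Merge it with one such member.

This partitions $V$ into connected *clusters*, each with between $m$ and $2Dm^2$ vertices.

**Lemma 10.** *There is a set $T\subseteq V$, whose elements we call terminals, with the following properties.*

* **(T1)** $p/2\le P^t\mathbf 1_T(x)\le2p$ *for all $x\in V$ and $t\ge\ell$.*
* **(T2)** $\nu_x(T)\ge p/4$ *for all $x\in V$.*
* **(T3)** *Every cluster meets $T$.*
* **(T4)** *For each $x\in V$ there is $z(x)\in T$ with $\sum_{v\in T\setminus\{z(x)\}}\Gamma(x,v)\le\tau$.*

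*Proof.* Call $y$ *heavy for* $x$ if $\Gamma(x,y)>\Delta^{-12}$. This relation is symmetric and reflexive. At most $2\ell\Delta^{12}\le\Delta^{13}$ vertices are heavy for a given $x$.

Let $N(y)$ be the set of $y'$ such that $y$ and $y'$ are both heavy for some vertex. This relation is also symmetric and reflexive, and $|N(y)|\le\Delta^{26}$.

Mark vertices independently with probability $p$. Put $y$ in $T$ if $y$ is marked and no other vertex of $N(y)$ is marked. Then $3p/4\le\Pr(y\in T)\le p$. For each $x$, at most one terminal is heavy for $x$.

Let $\mu$ be a finitely supported probability measure with all atoms at most $1/m$. Changing the mark at $y$ changes $\mu(T)$ by at most $c_y=\mu(N(y))$. We have $c_y\le\Delta^{26}/m$ and $\sum_yc_y\le\Delta^{26}$. McDiarmid's inequality gives
$$\Pr\big(\mu(T)\notin[p/2,2p]\big)\le2\exp\Big(-\frac{p^2m}{8\Delta^{52}}\Big)=2e^{-\Delta^8/8}\le e^{-\Delta}.$$
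We declare this event bad for each of the following measures, all of which have atoms at most $1/m$:

* the measures $P^\ell(x,\cdot)$ and $\nu_x/\nu_x(V)$, for each $x\in V$;
* the uniform measure on each cluster.

For each $x$ we add one more bad event: the sum of $\Gamma(x,y)$ over the marked vertices $y$ that are not heavy for $x$ exceeds $\tau$. This sum has mean at most $2\ell p\le\tau/2$. The squares of its coefficients add up to at most $2\ell\Delta^{-12}$. By McDiarmid's inequality, the event has probability at most $\exp(-\Delta^2/(4\ell))\le e^{-\Delta}$.

Each bad event depends only on marks within distance $L+4\ell$ of its vertex or cluster. A ball of that radius has at most $\ell^{2L}$ vertices. So each event involves at most $2Dm^2\ell^{2L}$ marks, and each mark is involved in at most $4\ell^{2L}$ events. The dependency degree is therefore $e^{O(L\log\ell)}=e^{o(\Delta)}$. By the symmetric Local Lemma, some outcome avoids all bad events.

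This outcome satisfies (T2), (T3), and (T1) for $t=\ell$. Since $P$ is stochastic, (T1) follows for all $t\ge\ell$. For (T4), let $z(x)$ be the terminal that is heavy for $x$ if there is one, and any terminal otherwise. ∎

Fix such a set $T$. We record three consequences.

First, $z(u)=u$ for $u\in T$, because $\Gamma(u,u)\ge1>\tau$. Second, (T1) gives
$$P^i\Gamma\mathbf 1_T(x)\le4\ell p\qquad(i\ge\ell,\ x\in V). \tag{6}$$
Third, if $n<\infty$, summing (T1) over $x$ gives $pn/2\le|T|\le2pn$. If $n=\infty$, then $T$ is infinite by (T3).

## 6. Joining the terminals

For each $u\in T$ and each integer $t\in[R,L]$, sample $d$ copies of the chain $(X_0,\dots,X_t)$, started at $u$ and conditioned on $X_t\in T$. All samples are independent, and different samples count as different walks. At most $\Delta$ walks start at each terminal.

Let $F^*$ be the multigraph on $T$ with one edge for each sampled walk, joining its two ends. Loops and pairs of parallel edges count as cycles of lengths $1$ and $2$.

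Consider a sampled walk $W$ of length $t$. Its position $i\in\{0,\dots,t\}$ is *initial* if $i<\ell$, *final* if $i>t-\ell$, and *middle* otherwise. Initial positions are *owned* by the terminal $W_0$, and final positions by the terminal $W_t$. Middle positions have no owner. A *collision* is a pair of positions on two different walks that occupy the same vertex and are not both owned by the same terminal.

Call a finite set $S\subseteq T$ *small* if $|S|\le\Delta^{-3}|T|$. If $n=\infty$, every finite set is small. Put
$$g=\frac{\log n-31\log\Delta}{\log(32\Delta)},$$
with $g=\infty$ if $n=\infty$. Note that $g>2$.

**Lemma 11.** *The walks can be chosen so that all of the following hold.*

* **(F1)** *There are no collisions.*
* **(F2)** *All walks of length $L$ are tame. At least $d/16$ exact walks start at each terminal.*
* **(F3)** *$F^*$ has no cycle of length at most $g$. In particular, $F^*$ is simple.*
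* **(F4)** *Each terminal has at most $88\Delta$ neighbours in $F^*$.*
* **(F5)** *Each nonempty small set $S$ spans fewer than $2|S|$ edges of $F^*$.*
* **(F6)** *If $n<\infty$, $S$ is not small and $|S|\le|T|/2$, then at least $|S|$ walks of length $L$ go from $S$ to $T\setminus S$.*

*Proof.* We use Lemma 5, where $\xi_u$ is the collection of walks starting at $u$. For each of the six properties we give bad events whose load is $o(1)$.

By (T1), conditioning multiplies the probability of each walk ending in $T$ by a factor between $1/(2p)$ and $2/p$. So a sampled walk $W$ of length $t$ from $u$ satisfies
$$\Pr(W_i=x,\ W_t=v)\le\frac2pP^i(u,x)P^{t-i}(x,v)\qquad(v\in T). \tag{7}$$
Summing over $v$ and using (T1) gives
$$\Pr(W_i=x)\le4P^i(u,x)\qquad(i\le t-\ell). \tag{8}$$

**(F1).** For terminals $u,u'$, possibly equal, take the event that a walk from $u$ collides with a walk from $u'$. Its support is $\{u,u'\}$. The load at $u$ is at most four times the expected number of collisions involving a walk from $u$.

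By (8), symmetry of $P$ and (T1), the expected number of middle positions occupying a given vertex $x$ is at most
$$d\sum_{t=R}^L\sum_{i=\ell}^{t-\ell}4P^i\mathbf 1_T(x)\le8\Delta Lp. \tag{9}$$
Put $\Gamma_0=\sum_{j=0}^{\ell-1}P^j$, so that $\Gamma_0\le\Gamma$ entrywise. By (7), (8) and (T1), the expected number of positions that occupy $x$ and are owned by $v$ is at most
$$d\sum_{t=R}^L\sum_{j=0}^{\ell-1}\Big(4P^j(v,x)+\frac2p\,P^{t-j}\mathbf 1_T(x)\,P^j(x,v)\Big)\le8\Delta\Gamma_0(x,v). \tag{10}$$

Now fix a walk $W$ of length $t$ from $u$, and a position $i$ on it. The other walks are independent of $W$. So (9) and (10) bound their expected numbers of positions even after conditioning on $W$.

By (9), position $i$ collides with at most $8\Delta Lp$ middle positions in expectation. We bound its expected number of collisions with owned positions in three cases.

*Position $i$ is a middle position.* By (8), (10) and (6), the expectation is at most
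$$32\Delta\, P^i\Gamma\mathbf 1_T(u)\le128\Delta\ell p.$$

*Position $i$ is initial.* Only owners $v\ne u$ matter, and $P^i\Gamma_0\le\Gamma$ entrywise. By (8), (10) and (T4), the expectation is at most
$$32\Delta\sum_{v\in T\setminus\{u\}}(P^i\Gamma_0)(u,v)\le32\Delta\tau.$$

*Position $i$ is final.* Only owners $v\ne W_t$ matter, and $P^{t-i}\le\Gamma$ entrywise. By (7) and (10), the expectation is at most
$$\frac{16\Delta}{p}\sum_{x\in V}P^i(u,x)\sum_{\substack{v,v'\in T\\ v\ne v'}}\Gamma(x,v)\Gamma(x,v').$$
In each term at least one of $v,v'$ differs from $z(x)$. By (T4), the inner sum is at most $2\tau\,\Gamma\mathbf 1_T(x)$. Since $i\ge\ell$, (6) bounds the whole expression by $128\Delta\ell\tau$.

The walks from $u$ have at most $\Delta(L+1)$ positions. The load is therefore $O(\Delta^2L^2\tau)=o(1)$.

**(F2).** The failure of (F2) for the walks from $u$ has support $\{u\}$. By (5), the probability that some walk of length $L$ from $u$ is not tame is at most $2dL^2\zeta/p=o(1)$.

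The number of exact walks from $u$ is a sum of independent indicators. By (T2), its mean is at least $\frac d{2p}\nu_u(T)\ge d/8$. By (2), it is less than $d/16$ with probability at most $e^{-d/80}=o(1)$.

**A matrix for (F3)–(F5).** Define a symmetric matrix on $T$ by
$$J(u,v)=\frac{2d}p\sum_{t=R}^LP^t(u,v).$$
The expected number of walks from $u$ to $v$ is at most $J(u,v)$. By (T1), the row sums of $J$ are at most $4\Delta$.

For any list of pairs $u_1v_1,\dots,u_rv_r$ of terminals, independence and a union bound give
$$\Pr(\text{these pairs are joined by }r\text{ distinct walks})\le\prod_{i=1}^r2J(u_i,v_i). \tag{11}$$
We will apply Lemma 6 to $2J$, with $\rho=8\Delta$.

By (4), we can write $J=\alpha\mathbf 1\mathbf 1^{\mathsf T}+J_0$, where $J_0$ is symmetric and
$$0\le\alpha\le\frac{2\Delta}{pn},\qquad\|J_0\|\le\frac{2\Delta\zeta}p\le\Delta^{-3}.$$
If $n=\infty$, then $\alpha=0$. If $n<\infty$, then $\alpha|T|\le4\Delta$, so the absolute row sums of $J_0$ are at most $8\Delta$.

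**(F3).** For each finite $S$ with $1\le|S|\le g$, take the event that $F^*$ has a cycle with vertex set $S$. Its support is $S$. By (11), the load at $u$ is at most $\sum_{1\le s\le g}4^sJ^s(u,u)$.

If $n=\infty$, this is at most $\sum_{s\ge1}(4\Delta^{-3})^s=o(1)$. If $n<\infty$, we use the telescoping identity
$$J^s=J_0^s+\alpha\sum_{i=0}^{s-1}J^i\mathbf 1\mathbf 1^{\mathsf T}J_0^{\,s-1-i}.$$
Together with the row sum bounds, it gives
$$J^s(u,u)\le\Delta^{-3s}+\alpha\sum_{i=0}^{s-1}(4\Delta)^i(8\Delta)^{s-1-i}\le\Delta^{-3s}+\frac{(8\Delta)^s}{pn}.$$
Since $(32\Delta)^g=pn/\Delta$, the load is at most $o(1)+2/\Delta=o(1)$.

**(F4).** Take the events that a given star with $88\Delta$ leaves appears in $F^*$. Each is supported on the vertices of the star. By (11) and Lemma 6(b), the load is $o(1)$.

**(F5).** For each small $S$ of size $s\ge1$, take the event that $F^*[S]$ is connected and has at least $2s$ edges. Its support is $S$. Avoiding these events gives (F5), by summing over components.

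The expected number of walks with both ends in $S$ is at most
$$\langle\mathbf 1_S,J\mathbf 1_S\rangle\le\alpha s^2+\Delta^{-3}s\le5\Delta^{-2}s.$$
On the bad event, some $s-1$ walks form a spanning tree of $S$, and $s$ further walks have both ends in $S$. By independence and a union bound, its probability is at most the total $2J$-weight of the spanning trees of $S$, multiplied by
$$\frac{(5\Delta^{-2}s)^s}{s!}\le(5e\Delta^{-2})^s.$$
By Lemma 6(a), the load is at most
$$\sum_{s\ge1}2^s(32\Delta)^{s-1}(5e\Delta^{-2})^s=o(1).$$

**(F6).** Let $n<\infty$ and $\Delta^{-3}|T|<s=|S|\le|T|/2$. The number of walks of length $L$ from $S$ to $T\setminus S$ is a sum of independent indicators, determined by the variables in $S$. By (4) and $|T|\ge pn/2$, its mean is at least
$$\frac d{2p}\langle\mathbf 1_S,P^L\mathbf 1_{T\setminus S}\rangle\ge\frac d{2p}\Big(\frac{s|T|}{2n}-\zeta\sqrt{s|T|}\Big)\ge\frac{ds}{2p}\Big(\frac p4-\zeta\Delta^{3/2}\Big)\ge\frac{ds}{10}.$$
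By (2), it is less than $s$ with probability at most $e^{-ds/20}$. There are at most $(e|T|/s)^s\le(e\Delta^3)^s$ sets of size $s$. So the load is at most
$$\sum_{s\ge1}(2e\Delta^3e^{-d/20})^s=o(1).$$

For large $\ell$ every total load is at most $1/2$, and Lemma 5 applies. ∎

## 7. Building the spanning subgraph

Fix walks as in Lemma 11. Let $F$ be the spanning subgraph of $F^*$ formed by the exact walks and the walks of length $L$. It is simple and has maximum degree at most $88\Delta$. We claim that
$$h(F)\ge1. \tag{12}$$
For a nonempty small set $S$, (F2) and (F5) give $|\partial_FS|\ge(d/16-2)|S|\ge|S|$. The remaining sets are covered by (F6).

### The construction

For each edge $e$ of $F$, let $Q_e$ be a shortest path between its ends in the trace of its walk. By (F2) and Lemma 9, the length of $Q_e$ lies in $[R,L]$. It equals $R$ if the walk is exact.

For an end $u$ of $e$, let $Q_{e,u}$ be the subpath of $Q_e$ of length $\ell$ that starts at $u$. The two such subpaths of $Q_e$ are disjoint. Let $Q'_e$ be the subpath between them, which has length at least $R-2\ell$.

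Suppose that $x$ lies on both $Q_e$ and $Q_f$, where $e\ne f$. Then $x$ occupies a position on each of the two walks. By (F1), these positions are owned by the same terminal $u$. So $u$ is a common end of $e$ and $f$, and $x$ is within distance $\ell$ of $u$ in both traces. Since $Q_e$ and $Q_f$ are shortest paths in those traces, $x\in Q_{e,u}\cap Q_{f,u}$.

It follows that the connected graphs
$$B_u=\bigcup_{e\ni u}Q_{e,u}\qquad(u\in T)$$
are pairwise vertex-disjoint. It also follows that an interior vertex of $Q'_e$ lies on no other path $Q_f$ and in no $B_u$.

Replace each $B_u$ by a breadth-first spanning tree rooted at $u$. This tree has depth at most $\ell$. Let $H_0$ be the union of these trees and all the paths $Q'_e$. For each edge $e=uv$ of $F$,
$$\operatorname{dist}_{H_0}(u,v)\le\operatorname{length}(Q_e). \tag{13}$$

By (T3), every cluster meets $V(H_0)$. Within each cluster, attach the uncovered vertices one at a time, each by a single edge of $G$ to an already covered vertex of that cluster. This is possible because clusters are connected.

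Let $H$ be the resulting spanning subgraph of $G$. It consists of $H_0$ with a pendant tree of at most $2Dm^2$ vertices rooted at each vertex.

### Girth

Every cycle of $H$ lies in $H_0$. It cannot lie in a single one of the trees, so it uses some of the paths $Q'_e$, and it traverses each of these completely. The corresponding edges $e$ form a nonempty closed trail in $F$, which contains a cycle of $F$.

If $n=\infty$, (F3) makes this impossible, so $H$ is a forest. Otherwise (F3) gives $\operatorname{girth}(H)\ge(R-2\ell)g$. This is the first inequality in (3).

### Expansion

For $u\in T$, let $V_u$ consist of the vertices of $B_u$, the interior vertices of the paths $Q'_e$ whose walks start at $u$, and the vertices of the pendant trees rooted at all of these.

The sets $V_u$ partition $V$, and each $H[V_u]$ is connected. For every edge $uv$ of $F$, some edge of $H$ joins $V_u$ to $V_v$. Also
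$$|V_u|\le88\Delta(L+1)\cdot2Dm^2\le M:=\Delta^{243}.$$

Let $S\subseteq V$ be finite with $0<|S|\le n/2$, and put $b=|\partial_HS|$. Define
$$U=\{u:V_u\subseteq S\},\qquad U'=\{u:V_u\cap S=\emptyset\},\qquad Z=T\setminus(U\cup U').$$
For each $u\in Z$, the graph $H[V_u]$ contains an edge of $\partial_HS$. Hence $|Z|\le b$. At most $b$ edges of $F$ join $U$ to $U'$. Applying (12) to the smaller of $U$ and $U'$ gives
$$\min\{|U|,|U'|\}\le b+88\Delta b.$$
We have both $|S|\le M(|U|+|Z|)$ and $|S|\le|V\setminus S|\le M(|U'|+|Z|)$. Therefore
$$|S|\le M(88\Delta+2)b\le\Delta^{245}b.$$
This shows that $h(H)\ge\Delta^{-245}$.

### Diameter

Let $n<\infty$, and let $F_0$ be the spanning subgraph of $F$ formed by the exact walks. For nonempty $S\subseteq T$, let $S^+$ consist of $S$ and its $F_0$-neighbours. By (F2), $S^+$ spans at least $d|S|/16$ edges. By (F5), either $S^+$ is not small or $|S^+|>d|S|/32$.

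Put $r=\lceil\log n/\log(d/32)\rceil$. If the $F_0$-ball of radius $r$ around a terminal $u$ were small, it would have more than $(d/32)^r\ge n$ vertices. So it has more than $\Delta^{-3}|T|$ vertices.

Now enlarge this ball by repeatedly adding all its $F$-neighbours. By (12) and (F4), each step multiplies its size by at least $1+1/(88\Delta)$, as long as the size is at most $|T|/2$. After $\Delta^2$ steps it contains more than half of $T$.

By (13), more than half of the terminals are therefore within $H$-distance $Rr+L\Delta^2$ of $u$. Any two such sets of terminals intersect. Every vertex of $V_u$ is within $H$-distance $M$ of $u$. Hence
$$\operatorname{diam}(H)\le2Rr+2L\Delta^2+2M\le\frac{2R\log n}{\log(d/32)}+\Delta^{245}.$$
This is the second inequality in (3). It completes the proof of Proposition 8, and hence of Theorems 1 and 3. ∎
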